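\documentclass[leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}
\newtheorem{Def}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\lio}{\boldsymbol{\lambda}}
\newcommand{\mob}{\boldsymbol{\mu}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\vep}{\varepsilon}

\title{Quadratic forms of fixed discriminant, Chowla's conjecture of all orders and average orthogonality along short progressions}
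\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Chowla's conjecture of every order, at almost all scales, for the binary quadratic forms of any fixed non-square discriminant. As an application, let $P\in\Z[t]$ be an irreducible quadratic, and draw at random a modulus $d\le M$ together with a root $r$ of $P$ modulo $d$. Then the sequence of Liouville values $\lio(P(r+dh))$, $h\in\Z$, converges in law to independent fair signs as $M\to\infty$ in a set of logarithmic density one. Along almost all these progressions, $\lio(P(n))$ is therefore orthogonal to all the orbits of any given system of zero entropy.
\end{abstract}

\section{Introduction}

Let $\lio$ be the Liouville function, extended to $\Z\setminus\{0\}$ as an even function. Fix a non-square integer $D\equiv0,1\pmod 4$. Let $\cQ_D$ be the set of integral forms $Q=[a,b,c]=aX^2+bXY+cY^2$ with $b^2-4ac=D$, taken positive definite if $D<0$. Our main theorem is as follows.

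\begin{Th}\label{th:main}
Let $k\ge1$ and let $v_1,\dots,v_k\in\Z^2\setminus\{0\}$ be pairwise non-collinear. Let $\rho:\cQ_D\to\C$ depend only on the coefficients modulo some integer, and let $\psi$ be Riemann integrable with compact support in $(0,\infty)\times\R$. Set
\[
C(M):=\frac1M\sum_{Q=[a,b,c]\in\cQ_D}\psi\Big(\frac aM,\frac ba\Big)\,\rho(Q)\,\lio(Q(v_1))\cdots\lio(Q(v_k)).
\]
Then
\begin{equation}\label{eq:main}
\lim_{T\to\infty}\ \limsup_{X\to\infty}\ \frac1{\log T}\int_X^{XT}|C(M)|^2\,\frac{dM}M=0 .
\end{equation}
In particular, $C(M)\to0$ as $M\to\infty$ in a set of logarithmic density one.
\end{Th}

The sum has only $O(M)$ terms, and it involves $k$ integers of size about $M$. So it is as sparse as the sum $\sum_{n\le M}\lio(n+h_1)\cdots\lio(n+h_k)$ in Chowla's conjecture \cite{Ch}, whatever the value of $k$. For $D=-4$, the theorem concerns the products $\prod_i\lio(\|\gamma v_i\|^2)$ with $\gamma\in SL_2(\Z)$.

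For Chowla's original sum, the logarithmically averaged conjecture was proved by Tao for $k=2$ \cite{Ta1} and by Tao and Ter\"av\"ainen for odd $k$ \cite{TT1}. These cases also hold at almost all scales \cite{TT3}, and the case $k=2$ has recently been obtained at every scale \cite{OA}. Even orders $k\ge4$ are listed as open in \cite{Li}. By \cite{Ta2}, they are equivalent, in logarithmic form, to Sarnak's conjecture \cite{Sa} and to the orthogonality of $\lio$ to nilsequences on almost all very short intervals. For progress on longer intervals, see \cite{MRTTZ,Pi}. Correlations of all orders are known when the coefficients vary freely. If $a,b,c$ are independent, the $Q(v_i)$ are linear forms covered by \cite{GT1,GT2,GTZ}; see also \cite{BST,Te}. These arguments use at least $M^2$ polynomials of height $M$, and they do not apply once the discriminant is fixed.

Theorem~\ref{th:main} can be read as a statement on a single polynomial. For an irreducible quadratic $P\in\Z[t]$, put
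\[
\mathcal R(M):=\{(d,r):\ 1\le d\le M,\ 0\le r<d,\ d\mid P(r)\}.
\]
It is classical that $|\mathcal R(M)|\asymp M$. The symbol $\E$ denotes the average over a finite set.

\begin{Th}\label{th:poly}
There is a set $\mathcal M\subset\N$ of logarithmic density one such that, for all $k\ge1$ and all distinct integers $h_1,\dots,h_k$,
\[
\lim_{M\to\infty,\ M\in\mathcal M}\ \E_{(d,r)\in\mathcal R(M)}\lio(P(r+dh_1))\cdots\lio(P(r+dh_k))=0 .
\]
\end{Th}

El Abdalaoui, Lema\'nczyk and de la Rue \cite{ALR} showed that bounded multiplicative functions are orthogonal, on almost all short intervals, to a given polynomial phase with irrational leading coefficient. They deduced this from a form of Sarnak's conjecture in which the orbit may change from one interval to the next. That form, for all systems of zero entropy, is equivalent to Sarnak's conjecture itself \cite{AKLR}. For $\lio(P(n))$ and the progressions above, we obtain it with no restriction on the system.

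\begin{Th}\label{th:sarnak}
Let $S$ be a continuous map of a compact metric space $Y$, with zero topological entropy, and let $f\in C(Y)$. Then
\[
\lim_{H\to\infty}\ \limsup_{M\to\infty,\ M\in\mathcal M}\ \E_{(d,r)\in\mathcal R(M)}\ \sup_{y\in Y}\Big|\frac1H\sum_{0\le h<H}f(S^hy)\,\lio(P(r+dh))\Big|=0 .
\]
The same holds with $f(S^hy)$ replaced by $e^{2\pi ig(h)}$ and the supremum taken over all $g\in\R[t]$ of degree at most a given integer.
\end{Th}

The proof of Theorem~\ref{th:main} uses Furstenberg systems, as in Frantzikinakis and Host \cite{FH2}. Here they are measures on lattices in $\R^2$ whose points carry signs, and the horocycle flow takes the place of the shift. In Section~\ref{sec:tools} we adapt to this setting Tao's entropy decrement argument \cite{Ta1}, in the form of \cite{TT1,TT2}, and the theorem of Matom\"aki and Radziwi\l\l\ \cite{MR}. For the latter we follow their proof, with estimates for Hecke polynomials like those of J\"arviniemi and Ter\"av\"ainen \cite{JT}, who predicted such an extension.

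The step with no counterpart over $\Z$ is in Section~\ref{sec:nil}. There we prove the analogue of orthogonality to nilsequences on very short intervals (Theorem~\ref{th:nil}). A form satisfies $\lio(Q(pv))=\lio(Q(v))$, and the points $v$ and $pv$ belong to the \emph{same} local picture. The multiples of $p$ have density $p^{-2}$, too small for the criterion of K\'atai and Bourgain--Sarnak--Ziegler \cite{Ka,BSZ}. But if $p$ splits in $\Q(\sqrt D)$, multiplication by $p$ is a product of two maps of index $p$, and each of them preserves the Furstenberg system. This restores the criterion inside a single picture. We then conclude by the orthogonality of powers, as in \cite{ALR,FFKL,FH1}. Section~\ref{sec:proof} completes the proofs. It borrows the sieve weights of Green and Tao \cite{GT1}.

\section{Main tools}\label{sec:tools}

We may assume that the $v_i$ are primitive and that $|\rho|\le1$. Fix a positive multiple $q$ of $4D$ such that $\rho$ depends only on $Q\bmod q$, and extend $\rho$ to all forms modulo $q$. Let $\cP$ be the set of primes $p\equiv1\pmod q$, and $\cP_j:=\cP\cap[2^j,2^{j+1})$. Then $|\cP_j|\asymp2^j/j$ for large $j$. We write $e(t)=e^{2\pi it}$.

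\subsection{Labelled lattices}

Let $G=SL_2(\R)$, $\Gamma=SL_2(\Z)$, and
\[
a_M=\begin{pmatrix}M^{-1/2}&0\\0&M^{1/2}\end{pmatrix},\quad
u_t=\begin{pmatrix}1&0\\t&1\end{pmatrix},\quad
Q_0(x,y)=\kappa(x^2+\epsilon y^2),
\]
where $\kappa=\sqrt{|D|}/2$ and $\epsilon=-\operatorname{sgn}D$. Let $(r_\theta)$ be the one-parameter group preserving $Q_0$ which sends $(1,0)$ to $(\cos\theta,\sin\theta)$ if $D<0$, and to $(\cosh\theta,\sinh\theta)$ if $D>0$. Bases are always positively oriented and are viewed as matrices. The first coordinate of $v\in\R^2$ is denoted by $x(v)$.

\begin{Def}
A \emph{labelled lattice} is a triple $\omega=(\Lambda,Q,\xi)$, where $\Lambda\subset\R^2$ is a lattice of covolume~$1$, $Q:\Lambda\to\widehat\Z$ is a quadratic form of discriminant $D$, and $\xi:\Lambda\setminus\{0\}\to\{\pm1\}$ satisfies $\xi(nv)=\xi(v)$ for all integers $n\ne0$.
\end{Def}

The space $\Omega$ of labelled lattices is a bundle over $G/\Gamma$ with compact fibre. The group $G$ acts on it by moving $\Lambda$ together with $Q$ and $\xi$. Let $\mathcal Y$ be the set of lattices of covolume~$1$ on which $Q_0$ takes integer values. It is a finite union of periodic orbits of $(r_\theta)$. We embed it in $\Omega$ by $\Lambda\mapsto(\Lambda,Q_0,\lio\circ Q_0)$, and let $m_{\mathcal Y}$ be the probability measure on it proportional to $d\theta$.

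\begin{Def}
A \emph{Furstenberg measure} is a weak limit $\nu$ of measures
\begin{equation}\label{eq:nun}
\nu_n=\frac1{\log T_n}\int_{X_n}^{X_nT_n}(a_M)_*m_{\mathcal Y}\,\frac{dM}M,\qquad X_n,T_n\to\infty .
\end{equation}
\end{Def}

For $p\in\cP$, choose $t_p$ with $t_p^2\equiv D\pmod p$. If $Q=[a,b,c]$ in a basis of $\Lambda$, the matrix $J=\left(\begin{smallmatrix}-b&-2c\\2a&b\end{smallmatrix}\right)$ defines an endomorphism of $\Lambda\otimes\widehat\Z$ which does not depend on the basis. It satisfies $J^2=D$ and $Q\circ J=-DQ$. Hence
\[
L_p^\pm:=\{v\in\Lambda:\ Jv\equiv\pm t_pv\bmod p\}
\]
are two sublattices of index $p$ on which $p$ divides $Q$. We obtain continuous maps $R_p^\pm:\Omega\to\Omega$, commuting with $G$, by setting
\[
R_p^\pm(\Lambda,Q,\xi):=(p^{-1/2}L_p^\pm,\ Q/p,\ -\xi).
\]
Here $Q/p$ and $-\xi$ are restricted to $L_p^\pm$ and carried by the dilation. These maps do not change $J$. Since $(J\pm t_p)\Lambda\subset L_p^\pm$ locally at $p$, the sublattice $L_p^\mp$ of $L_p^\pm$ is $p\Lambda$. As $\xi(pv)=\xi(v)$, this gives
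\begin{equation}\label{eq:loop}
R_p^-R_p^+=R_p^+R_p^-=\mathrm{Id}.
\end{equation}

\begin{Prop}\label{pr:furst}
Every sequence \eqref{eq:nun} is tight, and every Furstenberg measure $\nu$ has the following properties.
\begin{enumerate}[(i)]
\item The law of $\Lambda$ is the Haar measure. Given $\Lambda$ and $Q\bmod q$, the lattices $L_p^+$, $p\in\cP$, are independent, and $L_p^+$ is uniform among the $p+1$ sublattices of index $p$.
\item The measure $\nu$ is invariant under all $a_M$, $u_t$ and $R_p^\pm$.
\end{enumerate}
\end{Prop}

\begin{proof}
For $\Gamma'$ of finite index in $\Gamma$, the translates by $a_M$ of a periodic orbit of $(r_\theta)$ equidistribute in $G/\Gamma'$ as $M\to\infty$ \cite{EM}. The space of pairs $(\Lambda,Q\bmod n)$ is a finite union of such quotients. This gives tightness and the law of $\Lambda$. It also shows that, given $\Lambda$, the law of $Q\bmod n$ is invariant under $SL_2(\Z/n)$. Taking for $n$ the product of $q$ and of finitely many primes of $\cP$, we get (i).

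Invariance under $a_M$ comes from the logarithmic average. Invariance under $u_t$ follows from
\begin{equation}\label{eq:horo}
a_Mr_{t/M}a_M^{-1}\longrightarrow u_t\qquad(M\to\infty).
\end{equation}
Finally, $\lio(n/p)=-\lio(n)$, so $R_p^\pm$ maps $\mathcal Y$ to itself. It is a bijection by \eqref{eq:loop}, and it commutes with $(r_\theta)$. Thus it preserves $m_{\mathcal Y}$, and so each $(a_M)_*m_{\mathcal Y}$.
\end{proof}

For $w\in C_c(G)$ and a sublattice $L\subset\Lambda$ of index $n$, put
\[
\Phi(\omega,\beta):=\rho(Q\circ\beta)\prod_{i\le k}\xi(\beta v_i),\qquad
F_{w,L}(\omega):=\sum_{\beta\text{ basis of }L}w(\beta/\sqrt n)\,\Phi(\omega,\beta),
\]
and $F_w:=F_{w,\Lambda}$. The number of non-zero terms is at most the number of elements of $\Gamma$ in $(\operatorname{supp}w)^{-1}\operatorname{supp}w$. So these functions are bounded uniformly in $L$ and $\omega$, and $F_w$ is continuous. Since $p\equiv1\pmod q$,
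\begin{equation}\label{eq:real}
F_w(R_p^+\omega)=(-1)^kF_{w,L_p^+}(\omega)\qquad(p\in\cP).
\end{equation}

Fix a smooth $\eta_0\ge0$ on $\R$, with compact support and integral~$1$. Given a continuous $\psi$ as in Theorem~\ref{th:main}, define
\begin{equation}\label{eq:w}
w\begin{pmatrix}x&x'\\y&y'\end{pmatrix}:=\psi(\kappa x^2,2x'/x)\,\eta_0(y/x)\quad\text{if }x>0,
\end{equation}
and $w=0$ if $x\le0$. Then $w\in C_c(G)$.

\begin{Lemma}\label{le:unfold}
There is $c_0>0$ such that $\int F_w(a_M\omega)\,dm_{\mathcal Y}(\omega)=c_0C(M)+o(1)$ as $M\to\infty$.
\end{Lemma}

\begin{proof}
The bases of the lattices of $\mathcal Y$ form the disjoint union of the cosets $SO(Q_0)g_Q$, $Q\in\cQ_D$, where $Q=Q_0\circ g_Q$. So the integral equals
\[
c_0\sum_Q\rho(Q)\prod_i\lio(Q(v_i))\int_{SO(Q_0)}w(a_Mrg_Q)\,dr,
\]
where $dr$ is $d\theta$ on each component. If $a_Mrg_Q$ lies in the support of $w$ and has entries $x,x',y,y'$, then $a=\kappa Mx^2+O(1/M)$ and $b=2\kappa Mxx'+O(1/M)$. On the relevant component, $y/x$ equals $M\tan\theta$ or $M\tanh\theta$ after a shift of $\theta$. Hence the inner integral is $M^{-1}(\psi(a/M,b/a)+o(1))$. The same computation without signs, for a majorant of $|\psi|$, shows that only $O(M)$ forms contribute.
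\end{proof}

Without signs, this computation and the equidistribution used above also show that the points $(a/M,b/a)$, each with mass $1/M$, converge to an absolutely continuous measure. By approximation and linearity, it is therefore enough to prove Theorem~\ref{th:main} for smooth $\psi\ge0$ such that
\begin{equation}\label{eq:supp}
x(\beta v_i)\ne0\qquad\text{for all }\beta\in\operatorname{supp}w\text{ and all }i\le k .
\end{equation}
Indeed, \eqref{eq:supp} only excludes finitely many values of $b/a$.

\subsection{Entropy decrement}

\begin{Prop}\label{pr:entropy}
Let $\nu$ be a Furstenberg measure, and let $w\in C_c(G)$ be any function satisfying \eqref{eq:supp}. There are $\vep_j\ge0$ with $\sum_j\vep_j^2/j<\infty$ such that, for all large $j$,
\[
\int|F_w|^2\,d\nu\le\int\E_{p\in\cP_j}\ \E_{[\Lambda:L]=p}|F_{w,L}|^2\,d\nu+\vep_j .
\]
\end{Prop}

\begin{proof}
Let $V_j=\{(x,y):0<|x|\le A2^{j/2},\ |y|\le A|x|\}$. By \eqref{eq:supp}, we can choose $A$ so that, for $L$ of index $p\in\cP_j$, the function $F_{w,L}$ depends only on $\Lambda$, $L$, $Q\bmod q$ and $\xi|_{V_j}$. Let $\mathcal G_j$ be the $\sigma$-algebra generated by $\Lambda$, $Q\bmod q$ and the $L_p^+$ with $p<2^j$. Put $Z_j=(L_p^+)_{p\in\cP_j}$ and
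\[
h_j=\mathbf H(\xi|_{V_j}\mid\mathcal G_j),\qquad I_j=\mathbf I(\xi|_{V_j};Z_j\mid\mathcal G_j),
\]
where $\mathbf H$ and $\mathbf I$ denote entropy and mutual information. By Siegel's mean value formula, the expected number of points of $\Lambda$ in $V_0$ is finite, so $h_0<\infty$.

We have $V_{j+1}=u_{A/2}a_{1/2}V_j\cup u_{-A/2}a_{1/2}V_j$. Both maps preserve $\nu$ and $\mathcal G_{j+1}$. Hence
\[
h_{j+1}\le2\,\mathbf H(\xi|_{V_j}\mid\mathcal G_{j+1})=2(h_j-I_j),
\]
and $\sum_jI_j2^{-j}\le h_0$.

Let $B$ be a bound for all the $|F_{w,L}|^2$, and set
\[
\Psi=\E_{p\in\cP_j}\Big(|F_{w,L_p^+}|^2-\E_{[\Lambda:L]=p}|F_{w,L}|^2\Big).
\]
Condition on $\mathcal G_j$. If $Z_j$ were independent of $\xi|_{V_j}$, then Proposition~\ref{pr:furst}(i) and Hoeffding's lemma would bound the mean of $e^{s\Psi}$ by $\exp(s^2B^2/(8|\cP_j|))$. The variational inequality for relative entropy thus gives
\[
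s\int\Psi\,d\nu\le I_j+\frac{s^2B^2}{8|\cP_j|}\qquad(s>0).
\]
So $\int\Psi\,d\nu\le\vep_j:=B(I_j/(2|\cP_j|))^{1/2}$, and $\vep_j^2/j\ll I_j2^{-j}$. It remains to note that $\int|F_{w,L_p^+}|^2d\nu=\int|F_w|^2d\nu$, by \eqref{eq:real} and Proposition~\ref{pr:furst}(ii).
\end{proof}

\subsection{The Liouville function in narrow sectors}

Let $\mathcal O$ be the ring of integers of $\Q(\sqrt D)$, with conjugation $z\mapsto\bar z$ and norm $\Nm$. Fix an integer $m\ge3$; implied constants in this subsection may depend on $D$ and $m$. Call $z$ \emph{positive} if it is non-zero and, when $D>0$, totally positive. The group of positive units congruent to $1$ modulo $m$ is trivial if $D<0$. If $D>0$, it has a generator $e_0$. Let $\cZ$ be the set of positive elements of $\mathcal O$ modulo this group. Define $\theta:\cZ\to\R/\Z$ by
\[
\theta(z)=\frac{\arg z}{2\pi}\quad(D<0),\qquad\theta(z)=\frac{\log(z/\bar z)}{\log(e_0/\bar e_0)}\quad(D>0).
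\]
Then $\theta(zz')=\theta(z)+\theta(z')$, and $\cZ$ has $cZ+O(\sqrt Z)$ elements of norm at most $Z$. An element is \emph{primitive} if no rational prime divides it. Let $\Pi$ be the set of $\pi\in\cZ$ with $\pi\equiv1\pmod m$ whose norm is a prime not dividing $mD$. These correspond to the prime ideals of degree one in the principal narrow ray class, up to finitely many, so they have positive density.

\begin{Lemma}\label{le:hecke}
The following estimates hold, with $n$ running over the integers.
\begin{enumerate}[(a)]
\item If $c$ is supported on primitive $z$ with $\Nm z\le Z$, then
\[
\sum_{|n|\le T}\Big|\sum_zc(z)e(n\theta(z))\Big|^2\ll(T+Z)\sum_z|c(z)|^2 .
\]
\item If $0<|n|\le Z^{11/10}$, then $\sum_{\Nm z\le Z}e(n\theta(z))\ll Z^{49/50}$.
\item If $0<|n|\le X$ and $\exp((\log X)^{3/4})\le Y\le X$, then
\[
\sum_{\pi\in\Pi,\ \Nm\pi\le Y}e(n\theta(\pi))\ll Y\exp(-(\log X)^{1/20}).
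\]
\item Let $S(n)=Y^{-1}\sum_{\pi\in I}e(n\theta(\pi))$, where $I\subset\Pi$ has its norms in $(Y,2Y]$. Let $B(n)=Z^{-1}\sum_zc(z)e(n\theta(z))$, where $c$ is bounded and supported on primitive $z$ with $\Nm z\ll Z$. If $\ell\ge1$ and $Y^\ell Z\ge X$, then
\[
\sum_{|n|\le X}|S(n)^\ell B(n)|^2\ll(2\ell)^{2\ell}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) For distinct primitive positive $z,z'$ we have $|z\bar z'-\bar zz'|\ge1$. So the points $\theta(z)$ are $\gg1/Z$ apart, and the large sieve applies.

(b) We sum over the lattice points of a fundamental sector. If $|n|\le Z^{1/3}$, the sum differs by $O(|n|\sqrt Z)$ from the corresponding integral, which vanishes. Otherwise, we sum along the lines $z+\Z$. The third derivative of $\theta$ in this direction is a non-zero multiple of $z^{-3}-\bar z^{-3}$, which has simple zeros on finitely many rays. Put $\delta=1/50$. Discard the $O(Z^{1-\delta})$ points within angle $Z^{-\delta}$ of these rays or within distance $Z^{1/2-\delta}$ of $0$. On the rest, the third derivative of $n\theta$ has size between constant multiples of $\lambda=|n|Z^{-3/2-\delta}$ and $Z^{4\delta}\lambda$. By van der Corput's test \cite[Theorem~5.11]{Ti}, each of the $O(\sqrt Z)$ lines contributes
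\[
\ll Z^{1/2+2\delta}\lambda^{1/6}+Z^{1/4}\lambda^{-1/6}\ll Z^{1/2-\delta}.
\]

(c) Detecting the ray class by characters, we get sums over primes of Hecke characters of fixed modulus, infinite order and frequency $O(|n|)$. By Coleman \cite{Co}, their $L$-functions have no zero in
\[
\operatorname{Re}s\ge1-c(\log V)^{-2/3}(\log\log V)^{-1/3},\qquad V=|n|+|\operatorname{Im}s|+16 .
\]
The usual contour shift gives the bound.

(d) Let $\tau_I(z)$ be the number of ideal divisors of $z$ composed of primes of $I$. The coefficient of $z$ in $S^\ell B$ is $\ll\ell!\,\tau_I(z)/(Y^\ell Z)$, and it vanishes unless $\Nm z\ll Z':=(2Y)^\ell Z$. Also $z=bz_0$, where $z_0$ is primitive and $b\in\N$ is composed of norms of elements of $I$. Since $\sum_{\pi\in I}1/\Nm\pi\ll1$, we have $\sum_{\Nm z\le U}\tau_I(z)^2\ll U$ and $\sum_b\tau_I(b)/b\ll1$. By (a), the terms with a given $b$ have $\ell^2$-norm $\ll\ell!\,2^\ell\tau_I(b)/b$ on $|n|\le X$. We conclude by summing over $b$.
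\end{proof}

For $\eta\in L^1(\R)$ and $T\ge1$, put $\eta_T(t)=T\sum_{l\in\Z}\eta(T(t+l))$.

\begin{Prop}\label{pr:mr}
For each coset $\mathcal C$ of $m\mathcal O$, each $\varphi\in C_c^\infty(0,\infty)$ and each $\eta\in L^1(\R)$,
\[
\lim_{H\to\infty}\limsup_{X\to\infty}\int_0^1\Big|\frac1X\sum_{z\in\cZ,\ z\in\mathcal C}\lio(\Nm z)\,\varphi\Big(\frac{\Nm z}X\Big)\,\eta_{X/H}(\theta(z)-t)\Big|\,dt=0 .
\]
\end{Prop}

\begin{proof}
\emph{Reductions.} The integral changes little if we modify $\eta$ slightly in $L^1$, or remove a set of $z$ of small density. So we may assume that $\widehat\eta$ has compact support. Write $z=bz_0$ with $b\in\N$ and $z_0$ primitive. Large $b$ contribute little, and each fixed $b$ gives sums of the same shape. So we may replace $\lio(\Nm z)\one_{\mathcal C}(z)$ by its restriction $f(z)$ to primitive elements. For $\pi\in\Pi$ we have $f(\pi z)=-f(z)$, unless $\bar\pi\mid z$, in which case $f(\pi z)=0$.

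Let $K$ be a large constant. Put
\[
Y_j=\exp\big(e^{K(2j)^3}\big),\qquad Y_j'=\exp\big(e^{K(2j+1)^3}\big)\qquad(1\le j\le J),
\]
where $J$ is maximal with $Y_J'\le\exp(\sqrt{\log X})$. Then $\log Y_J=(\log X)^{1/2-o(1)}$. Put also $Y_{J+1}=\exp((\log X)^{3/4})$ and $Y'_{J+1}=\exp((\log X)^{4/5})$. Let $\Pi_j$ be the set of $\pi\in\Pi$ with $Y_j<\Nm\pi\le Y_j'$, and let $k_j(z)$ count the $\pi\in\Pi_j$ dividing $z$. Let $\mathcal S$ be the set of $z$ with $k_j(z)\ge1$ for all $j\le J+1$. We have $\sum_{\Pi_j}1/\Nm\pi\gg Kj^2$ for $j\le J$, and this sum tends to infinity for $j=J+1$. By the Tur\'an--Kubilius inequality, the complement of $\mathcal S$ has density $O(1/K)+o(1)$. Set
\[
A(n)=\frac1X\sum_{z\in\mathcal S}f(z)\varphi(\Nm z/X)e(n\theta(z)).
\]
The function $\lio(\Nm\mathfrak a)$ has mean zero on each narrow ray class of ideals, by the non-vanishing of Hecke $L$-functions on $\operatorname{Re}s=1$. Hence $A(0)=O(1/K)+o(1)$. By Parseval's identity, it is enough to prove
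\begin{equation}\label{eq:goal}
\lim_{K\to\infty}\limsup_{X\to\infty}\sum_{0<|n|\le X/Y_1'}|A(n)|^2=0 .
\end{equation}

\emph{Factorization.} Fix $j\le J+1$. Cut $(Y_j,Y_j']$ into $V_j\ll Kj\log Y_j'$ intervals $(Y,Y^+]$ with $Y^+/Y\le1+1/(Kj)$; we call them the intervals of level $j$. Let $\mathcal S_j$ be defined as $\mathcal S$, without the condition on $k_j$. Put
\[
S_Y(n)=\frac1Y\sum_{\substack{\pi\in\Pi\\Y<\Nm\pi\le Y^+}}e(n\theta(\pi)),\qquad
B_Y(n)=\frac YX\sum_{z\in\mathcal S_j}\frac{f(z)\varphi(Y\Nm z/X)}{1+k_j(z)}e(n\theta(z)).
\]
We claim that
\begin{equation}\label{eq:ramare}
A(n)=-\sum_{Y\text{ of level }j}S_Y(n)B_Y(n)+E_j(n),\qquad\sum_{|n|\le X}|E_j(n)|^2\ll\frac1{(Kj)^2}+\frac1{\log Y_j}.
\end{equation}
Compare the coefficients of $e(n\theta(z))/X$ on both sides. If $z$ is primitive, the difference is $O(1/(Kj))$, unless $\pi^2\mid z$ for some $\pi\in\Pi_j$. In that case, of density $O(1/Y_j)$, it is $O(1)$. The non-primitive $z$ that occur have the form $pz_0$, with $z_0$ primitive, $p>Y_j$ prime and $p^2\Nm z_0\asymp X$. Each has coefficient $O(1)$, and $\theta(z)=\theta(z_0)$. Together they give to $z_0$ the coefficient $O\big((X/\Nm z_0)^{1/2}/\log(X/\Nm z_0)\big)$, and the squares of these sum to $O(X/\log Y_j)$. Now \eqref{eq:ramare} follows from Lemma~\ref{le:hecke}(a). The errors $E_j$ contribute $O(K^{-2})$ in total to \eqref{eq:goal}.

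\emph{Partition of the frequencies.} Let $\alpha=1/200$ and $\alpha_j=\alpha(1-2^{-j})$. Put $n$ in $\mathcal T_j$ if $j\le J$ is the first level at which $|S_Y(n)|\le Y^{-\alpha_j}$ for all $Y$. If there is no such level, put $n$ in $\mathcal T_{J+1}$. On $\mathcal T_j$ we use \eqref{eq:ramare} at level $j$, and the Cauchy--Schwarz inequality in $Y$.

By Lemma~\ref{le:hecke}(a), the set $\mathcal T_1$ contributes $O(V_1^2Y_1^{-2\alpha_1})$.

Let $2\le j\le J$. For each $n\in\mathcal T_j$, there is $U$ of level $j-1$ with $|S_U(n)|>U^{-\alpha_{j-1}}$. Fix $U$, fix $Y$ of level $j$, and let $\ell=\lceil\log Y/\log U\rceil$. By Lemma~\ref{le:hecke}(d), the sum of $|S_YB_Y|^2$ over the corresponding $n$ is
\[
\ll Y^{-2\alpha_j}U^{2\ell\alpha_{j-1}}(2\ell)^{2\ell}\le Y^{-2\alpha2^{-j}}\,U\,(2\ell)^{2\ell}\le Y_j^{-\alpha2^{-j}}.
\]
The last step holds for large $K$, because $\log Y'_{j-1}/\log Y_j$ and $\log\log Y_j'/\log Y_{j-1}$ are then much smaller than $\alpha2^{-j}$. So $\mathcal T_j$ contributes $O(V_j^2V_{j-1}Y_j^{-\alpha2^{-j}})$. The sum of all these contributions tends to $0$ as $K\to\infty$.

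Finally, for each $n\in\mathcal T_{J+1}$ there is $U$ of level $J$ with $|S_U(n)|>U^{-\alpha}$. Lemma~\ref{le:hecke}(d), with $B=1$ and $\ell=\lceil\log X/\log U\rceil$, gives $|\mathcal T_{J+1}|\le X^{2\alpha+o(1)}$. Let $Y$ be of level $J+1$, so that $X/Y=X^{1-o(1)}$. The Hal\'asz--Montgomery inequality and Lemma~\ref{le:hecke}(b) give
\[
\sum_{n\in\mathcal T_{J+1}}|B_Y(n)|^2\ll1+|\mathcal T_{J+1}|\,(X/Y)^{-1/50}\ll1 .
\]
By Lemma~\ref{le:hecke}(c), $S_Y(n)\ll\exp(-(\log X)^{1/20})$. Thus $\mathcal T_{J+1}$ contributes $o(1)$, and \eqref{eq:goal} is proved.
\end{proof}

\begin{Lemma}\label{le:major}
Let $\nu$ be a Furstenberg measure, $n\ge1$ and $\phi\in L^1(\R^2)$. Then
\[
\lim_{R\to\infty}\int\max_{\mathcal C\in\Lambda/n\Lambda}\Big|R^{-2}\sum_{v\in\mathcal C\setminus\{0\}}\xi(v)\phi(v/R)\Big|\,d\nu=0 .
\]
\end{Lemma}

\begin{proof}
By Siegel's formula, the integral is at most $\|\phi\|_1$. Using also $\xi(-v)=\xi(v)$, we may assume that $\phi(x,y)=\varphi(x)\eta(y/x)$ with $\varphi\in C_c^\infty(0,\infty)$ and $\eta\in C_c^\infty(\R)$. The integrand is then continuous and non-negative. So it suffices to bound its integral against $(a_M)_*m_{\mathcal Y}$ for large $M$.

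Fix $\Lambda_0\in\mathcal Y$. Choose a basis whose first vector satisfies $x>0$ and $Q_0>0$, and let $[a,b,c]$ be $Q_0$ in this basis. Identify $\Lambda_0$ with $a\Z+\frac{b+\sqrt D}2\Z\subset\mathcal O$, so that $\Nm v=aQ_0(v)$. A coset of $n\Lambda_0$ is a finite union of cosets of $m\mathcal O$, for a suitable $m$. The positive elements are the vectors $v=(Q_0(v)/\kappa)^{1/2}r_{\vartheta}(1,0)$, and $\vartheta$ is proportional to $\theta(v)$ up to a shift. On the support of the sum, the coordinates of $a_Mr_tv$ satisfy
\[
x=(Q_0(v)/(\kappa M))^{1/2}+o(1),\qquad y/x=M(t+\vartheta)+o(1)\qquad(M\to\infty).
\]
After integration in $t$, we obtain the expression of Proposition~\ref{pr:mr}, with $X=MR^2$ and $H=R^2$.
\end{proof}

\section{Orthogonality to nilsequences}\label{sec:nil}

\subsection{Orthogonality of powers}

We use the terminology of \cite{GTZ}. Let $\mathsf N/\Delta$ be a filtered nilmanifold of degree $s$, with connected and simply connected groups. A \emph{nilsequence} on a lattice is a function $f\circ g:v\mapsto f(g(v)\Delta)$, where $f$ is Lipschitz and $g$ is a polynomial map to $\mathsf N$. A polynomial map on a sublattice of finite index extends to the whole lattice. We say that $f$ has a \emph{vertical frequency} if the last group $\mathsf N_s$ of the filtration acts on it by a character.

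We pass to an ultralimit. Let $R$ be unbounded, and consider boxes $[-AR,AR]^2\subset\Z^2$ with $A$ bounded. If $f$ has a vertical frequency, choose a Lipschitz map $\chi$ from $\mathsf N/\Delta$ to the unit sphere of some $\C^d$, with the same frequency. Then $\chi\circ g$ is a nilcharacter of degree $s$, and
\begin{equation}\label{eq:nilchar}
f\circ g=\sum_i(\chi_i\circ g)\cdot\big((f\overline{\chi_i})\circ g\big),
\end{equation}
where the second factors are nilsequences of degree less than $s$. The \emph{symbol} of $\chi\circ g$ on a box is its class modulo nilsequences of degree less than $s$. We denote it by $[f\circ g]$. The following facts are proved in \cite[Appendix~E]{GTZ}.
\begin{itemize}
\item Symbols form an abelian group under the tensor product, with inverse given by conjugation. This group is torsion-free if $s\ge2$.
\item The dilation $v\mapsto pv$ multiplies symbols by $p^s$.
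\item A nilcharacter which correlates on a box with a nilsequence of degree less than $s$ has symbol zero on that box.
\end{itemize}
The second fact is the analogue of \cite[Lemma~3]{ALR}.

Call a function on $\Z^2$ \emph{biased} if its sum over some set $L\cap\mathcal K$ is $\gg R^2$ in modulus, where $L$ is a sublattice of bounded index and $\mathcal K$ is a convex subset of one of our boxes.

\begin{Lemma}\label{le:key}
Let $s\ge2$, let $f$ have a vertical frequency, and let $\phi,\phi_1,\phi_2$ be of the form $f\circ g$. Let $p_1\ne p_2$ be fixed positive integers. Assume that $\phi\overline{\phi_1}$, $\phi\overline{\phi_2}$ and $\phi_1(p_1\cdot)\overline{\phi_2(p_2\cdot)}$ are biased. Then $\phi_1(p_1\cdot)$ agrees on each box with a nilsequence of degree less than $s$.
\end{Lemma}

\begin{proof}
The indicator of $L\cap\mathcal K$ is approximated in mean by nilsequences of degree $1<s$. So, by \eqref{eq:nilchar} and the third fact, the hypotheses give $[\phi_1]=[\phi]=[\phi_2]$ and $p_1^s[\phi_1]=p_2^s[\phi_2]$ on each box. Hence $(p_1^s-p_2^s)[\phi]=0$, so $[\phi]=0$ and $[\phi_1(p_1\cdot)]=0$. We conclude by \eqref{eq:nilchar}.
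\end{proof}

\subsection{Local uniformity}

Let $\mathbb D_R$ be the disc of radius $R$ centred at $0$. For a lattice $L$, let $\langle\phi,\phi'\rangle_{L,R}$ be the mean of $\phi\overline{\phi'}$ over $(L\setminus\{0\})\cap\mathbb D_R$. Fix a Furstenberg measure $\nu$. Let $\PP_T$ be the law of $(\omega,R)$, where $\omega$ has law $\nu$ and $\log R$ is independent and uniform on $[\log T,2\log T]$.

\begin{Th}\label{th:nil}
For each filtered nilmanifold and each Lipschitz function $f$ on it,
\[
\sup_g|\langle\xi,f\circ g\rangle_{\Lambda,R}|\longrightarrow0\quad\text{in $\PP_T$-probability as }T\to\infty,
\]
where the supremum is over all polynomial maps $g$ on $\Lambda$.
\end{Th}

\begin{proof}
We argue by induction on the degree $s\ge1$. We first fix a countable family of \emph{lower tests}, which are functions of $(\omega,R)$ tending to $0$ in probability. If $s\ge2$, they are the suprema in the statement, for all nilmanifolds of degree less than $s$ and a countable dense set of functions on each. If $s=1$, they are the maxima in Lemma~\ref{le:major}, for all $n$ and all $\phi(v)=e(\tau\cdot v)\one_{\mathbb D_1}(v)$ with $\tau\in\Q^2$.

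By Fourier approximation, we may assume that $f$ has a vertical frequency and that $|f|\le1$. Let $\mathcal N(\Lambda)$ be the set of functions $f\circ g$ on $\Lambda$. These sets are stable under restriction to sublattices and under rescaling. Suppose that the statement fails. Then there are $\delta\in(0,1)$ and arbitrarily large $T$ for which the following event has probability at least $\delta$:
\begin{equation}\label{eq:event}
\Lambda\text{ lies in a fixed compact set, and }|\langle\xi,\phi\rangle_{\Lambda,R}|\ge\delta\text{ for some }\phi\in\mathcal N(\Lambda).
\end{equation}

We use two elementary facts. First, in a probability space, let $\phi_1,\dots,\phi_n$ be bounded by $1$, and suppose that $|\langle\xi,\phi_i\rangle|\ge\sigma$ for all $i$ and $|\langle\phi_i,\phi_l\rangle|\le\sigma^2/2$ for $i\ne l$. The Cauchy--Schwarz inequality gives $n^2\sigma^2\le n+n^2\sigma^2/2$, so
\begin{equation}\label{eq:bessel}
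n\le2/\sigma^2 .
\end{equation}
Second, fix a finite set $\cP'\subset\cP$ and a sign $\pm$. By the Chinese remainder theorem, the functions $(p\one_{L_p^\pm}-1)/\sqrt{p-1}$, $p\in\cP'$, are asymptotically orthonormal on $\Lambda\cap\mathbb D_R$. So, once $R$ is large in terms of $\Lambda$ and $\cP'$, every $\phi$ with $|\phi|\le1$ satisfies
\begin{equation}\label{eq:tk}
\sum_{p\in\cP'}\frac1p\big|\langle\xi,\phi\rangle_{L_p^\pm,R}-\langle\xi,\phi\rangle_{\Lambda,R}\big|^2\le2 .
\end{equation}
We take for $\cP'$ a finite union of blocks $\cP_j$. We require that each block, and also $\sum_{p\in\cP'}1/p$, be large in terms of $\delta$. The \emph{weight} of a set of primes is the sum of their reciprocals.

\emph{Lists.} To each pair $(\omega,R)$ attach a maximal family of elements $\phi'\in\mathcal N(\Lambda)$ with $|\langle\xi,\phi'\rangle_{\Lambda,R}|\ge\delta/2$ and with mutual inner products at most $\delta^2/8$ in modulus. We call it the \emph{list} of $(\omega,R)$. By \eqref{eq:bessel} it has at most $8/\delta^2$ elements. It can be chosen measurably, since in a basis of $\Lambda$ there are only countably many possibilities for $\xi|_{\mathbb D_R}$. The list does not depend on any prime.

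Let $\mathcal B_p$ be the event that $|\langle\xi,\phi'\rangle_{L_p^-,R}|<\delta/4$ for some $\phi'$ in the list. By \eqref{eq:tk},
\[
\sum_{p\in\cP'}\PP_T(\mathcal B_p)/p\le256\,\delta^{-4}+o(1).
\]
By Proposition~\ref{pr:furst}(ii), the map $(\omega,R)\mapsto(R_p^+\omega,R/\sqrt p)$ changes $\PP_T$ by $o(1)$ in total variation. By Markov's inequality, outside an event of probability $\delta/2$, the primes $p\in\cP'$ for which $(R_p^+\omega,R/\sqrt p)\in\mathcal B_p$ have weight $O(\delta^{-5})$.

\emph{Two steps of index $p$.} We can thus find a sequence of pairs $(\omega,R)$, with $R\to\infty$, which satisfy \eqref{eq:event} and this last property, and along which each lower test tends to $0$ at $(\omega,R/p)$ for each $p\in\cP'$. Let $\phi$ be given by \eqref{eq:event}. Call $p\in\cP'$ \emph{good} if
\[
|\langle\xi,\phi\rangle_{L_p^+,R}|\ge\delta/2\qquad\text{and}\qquad(R_p^+\omega,R/\sqrt p)\notin\mathcal B_p .
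\]
By \eqref{eq:tk}, the other primes have weight $O(\delta^{-5})$. So in some block $\cP_j$, at least a quarter of the primes are good.

Let $p$ be good. By maximality, the restriction of $\phi$ to $L_p^+$ correlates with an element of the list of $(R_p^+\omega,R/\sqrt p)$. Rescaling, we get $\phi_p\in\mathcal N(L_p^+)$ with
\begin{equation}\label{eq:c1}
|\langle\phi,\phi_p\rangle_{L_p^+,R}|\ge\delta^2/8 .
\end{equation}
Recall that the sublattice $L_p^-$ of $L_p^+$ is $p\Lambda$. As $\mathcal B_p$ does not occur, $|\langle\xi,\phi_p\rangle_{p\Lambda,R}|\ge\delta/4$. Since $\xi(pv)=\xi(v)$, this means that
\begin{equation}\label{eq:c2}
|\langle\xi,\phi_p(p\,\cdot)\rangle_{\Lambda,R/p}|\ge\delta/4 .
\end{equation}
Apply \eqref{eq:bessel} on $\Lambda\cap\mathbb D_{R/2^j}$ to the functions $\phi_p(p\,\cdot)\one_{\mathbb D_{R/p}}$, for the good $p\in\cP_j$. We find two good primes $p_1<p_2$ with
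\begin{equation}\label{eq:c3}
|\langle\phi_{p_1}(p_1\cdot),\phi_{p_2}(p_2\cdot)\rangle_{\Lambda,R/p_2}|\gg\delta^2 .
\end{equation}

\emph{Conclusion.} Pass to a subsequence on which $p_1$ and $p_2$ are constant. Identify $\Lambda$ with $\Z^2$ by a basis in a fixed compact set, and extend $\phi_{p_1},\phi_{p_2}$ to $\Lambda$. If $s\ge2$, then \eqref{eq:c1}, \eqref{eq:c3} and Lemma~\ref{le:key} show that, in the ultralimit, $\phi_{p_1}(p_1\cdot)$ is a nilsequence of degree less than $s$. Then \eqref{eq:c2} contradicts the vanishing of the lower tests at $(\omega,R/p_1)$.

If $s=1$, then $\phi$ and $\phi_p$ are multiples of characters, with frequencies $\alpha,\alpha_p\in\R^2/\Z^2$. Since $p\Lambda\subset L_p^+$, \eqref{eq:c1} gives $p\alpha_p=p\alpha+O(1/R)$. Then \eqref{eq:c3} gives $(p_1-p_2)\alpha=O(1/R)$. So $p_1\alpha_{p_1}$ is within $O(1/R)$ of a rational point of bounded denominator, and \eqref{eq:c2} again contradicts the vanishing of the lower tests.
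\end{proof}

For $K\ge2$, define the normalized Gowers norm
\[
\mathcal U_K(\omega,R):=\|\xi\one_{\mathbb D_R}\|_{U^K(\Lambda)}\big/\|\one_{\mathbb D_R}\|_{U^K(\Lambda)},
\]
with $\xi(0):=1$. By the inverse theorem \cite{GTZ}, a function on $[-N,N]^2$ bounded by $1$ and with normalized $U^K$-norm at least $\delta$ has correlation $\gg_{K,\delta}1$ with some $f\circ g$, where $f$ belongs to a finite set depending on $K$ and $\delta$. (The two-dimensional statement follows from the one-dimensional one through the embedding $(x,y)\mapsto x+ANy$, with $A$ large in terms of $K$.) Hence Theorem~\ref{th:nil} yields
\begin{equation}\label{eq:gowers}
\lim_{T\to\infty}\int\mathcal U_K\,d\PP_T=0\qquad\text{for each }K\ge2 .
\end{equation}

\section{Application to correlations of all orders}\label{sec:proof}

\subsection{A sieve weight on the determinant}

Fix $K\ge2$ and a real smooth function $\chi$ supported in $[-1,1]$, with $\chi(0)=1$. Let $c_\chi=\int_0^1\chi'(t)^2dt$, and let $\sigma>0$ be small in terms of $K$ only. For large $\ell$ and $N$, put $W=q\,\ell!$ and
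\[
\varpi(n)=\one_{(n,W)=1}\frac{\log N^\sigma}{c_\chi}\Big(\sum_{d\mid n}\mob(d)\chi\Big(\frac{\log d}{\log N^\sigma}\Big)\Big)^2,\qquad
\varpi_0(n)=\frac W{\varphi(W)}\one_{(n,W)=1},
\]
where $\mob$ and $\varphi$ are the M\"obius and Euler functions. The mean of $\varpi_0\circ\det$ on $M_2(\Z)$ is $\prod_{p\mid W}(1-p^{-2})\le1$.

\begin{Lemma}\label{le:sieve}
Let $z_1,\dots,z_K\in\Z^2$ be pairwise non-collinear, and let $g\in C_c^\infty(M_2(\R))$ be real. Let $f_1,\dots,f_K$ be functions on $\Z^2$, and $\varrho$ a function on $M_2(\Z/W)$, all bounded by $1$. Then
\[
N^{-4}\sum_{\gamma\in M_2(\Z)}(\varpi-\varpi_0)(\det\gamma)\,g(\gamma/N)\,\varrho(\gamma)\prod_{i\le K}f_i(\gamma z_i)\ll\ell^{-2^{-K}}+o(1)
\]
as $N\to\infty$. The implied constant depends only on $g$ and the $z_i$. The estimate is uniform in $f_i$ and $\varrho$, and for $g$ in a compact family.
\end{Lemma}

\begin{proof}
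It suffices to treat each class $\gamma_0\bmod W$ with $(\det\gamma_0,W)=1$, and to bound the average of $(\varpi/\varpi_0-1)(\det\gamma)g(\gamma/N)\prod_if_i(\gamma z_i)$ over this class. Let $E_i$ be the matrix with second row zero and first row $z_i^\perp$, the vector obtained from $z_i$ by a quarter turn. Then $f_i(\gamma z_i)$ is invariant under $\gamma\mapsto\gamma+E_i$. We apply the Cauchy--Schwarz inequality once for each $i$, along multiples of $WE_i$. The $2^K$-th power of our average is then bounded by a constant times the average of
\begin{equation}\label{eq:box}
\prod_{\iota\in\{0,1\}^K}\Big(\frac\varpi{\varpi_0}-1\Big)(\det\gamma_\iota)\,g(\gamma_\iota/N),\qquad\gamma_\iota=\gamma+W\sum_it_i^{(\iota_i)}E_i .
\end{equation}
Here $\gamma\equiv\gamma_0$ runs over a box of side $O(N)$, and the $2K$ integers $t_i^{(0)},t_i^{(1)}$ run over $[1,N/W]$.

Let $p\nmid W$ be prime, and let all the variables be uniform modulo $p$. Then $p\mid\det\gamma_\iota$ with probability $1/p+O(1/p^2)$. If $\iota\ne\iota'$, then $p$ divides both $\det\gamma_\iota$ and $\det\gamma_{\iota'}$ with probability $O(1/p^2)$. Indeed, fix the second row of $\gamma$. Both determinants are then linear forms in the other variables. They are independent unless this row is proportional to $z_i^\perp$ for some $i$, which has probability $O(1/p)$. They are non-zero unless the row vanishes, which has probability $1/p^2$.

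These local densities are the only input in the Goldston--Y\i ld\i r\i m computation of \cite[Appendix~D]{GT1}, which runs as follows. For $I\subset\{0,1\}^K$, expand $\prod_{\iota\in I}\varpi(\det\gamma_\iota)$. The moduli are at most $N^{O_K(\sigma)}$. So each divisibility condition may be replaced by its density, with total error $o(1)$. After Fourier expansion of $\chi$, the sum over the moduli is an Euler product. It differs from the product of $|I|$ copies of the one for a single linear form by a factor $\prod_{p\nmid W}(1+O(p^{-2}))$. Hence the average of
\[
\prod_{\iota\in I}\frac\varpi{\varpi_0}(\det\gamma_\iota)\prod_{\iota\in\{0,1\}^K}g(\gamma_\iota/N)
\]
equals the average of $\prod_\iota g(\gamma_\iota/N)$, up to $O(1/\ell)+o(1)$. This main term does not depend on $I$, so it cancels when \eqref{eq:box} is expanded.
\end{proof}

\subsection{Forms of fixed discriminant}

\begin{proof}[Proof of Theorem~\ref{th:main}]
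Let $w\ge0$ be smooth, given by \eqref{eq:w}, and satisfy \eqref{eq:supp}. Take $X_n,T_n\to\infty$. We may assume that the measures \eqref{eq:nun} converge to some $\nu$. For $H\ge1$, put
\[
w_H(\beta)=\frac1H\int_0^Hw(u_t\beta)\,dt,\qquad\text{so that}\qquad F_{w_H}=\frac1H\int_0^HF_w\circ u_t\,dt .
\]
Then $w_H\ll1/H$ and $\int_Gw_H=\int_Gw$. The functions $F_{w_H,L}$ are bounded independently of $H$. The first rows of the elements of $\operatorname{supp}w_H$ are those of $\operatorname{supp}w$, so $w_H$ satisfies \eqref{eq:supp}.

By \eqref{eq:horo} and Lemma~\ref{le:unfold}, $\int F_{w_H}(a_M\omega)\,dm_{\mathcal Y}=c_0C(M)+o(1)$. The Cauchy--Schwarz inequality gives
\[
\limsup_{n\to\infty}\frac{c_0^2}{\log T_n}\int_{X_n}^{X_nT_n}|C(M)|^2\frac{dM}M\le\int|F_{w_H}|^2\,d\nu .
\]
So it is enough to prove that
\begin{equation}\label{eq:final}
\int|F_{w_H}|^2\,d\nu\ll1/H,
\end{equation}
with a constant independent of $H$.

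Fix $H$, and a compact set $\mathcal K$ of lattices. Use the sieve weight with $K=2k$ and $N=2^{j/2}$. For $p\in\cP_j$ and large $j$, we have $\varpi(p)\asymp j$ and $(p+1)|\cP_j|\asymp N^4/j$. Let $\chi_0\ge\one_{[1,2]}$ be smooth, non-negative and supported in $[1/2,4]$. By positivity,
\[
\Theta_j(\omega):=\E_{p\in\cP_j}\ \E_{[\Lambda:L]=p}|F_{w_H,L}|^2\ll N^{-4}\sum_n\varpi(n)\chi_0(n/N^2)\sum_{[\Lambda:L]=n}|F_{w_H,L}|^2,
\]
with a constant depending only on $k$ and $q$. Two bases of $L$ have the form $\beta$ and $\beta\tau$ with $\tau\in\Gamma$. Expanding the square, the right-hand side becomes
\begin{equation}\label{eq:expand}
\sum_{\tau\in\Gamma}N^{-4}\sum_{\beta\in\Lambda^2}\varpi(\det\beta)\,g_\tau(\beta/N)\,\Phi(\omega,\beta)\overline{\Phi(\omega,\beta\tau)},
\end{equation}
where
\[
g_\tau(\beta)=g(\beta)\,w_H\big(\beta\tau/\sqrt{\det\beta}\big),\qquad g(\beta)=\chi_0(\det\beta)\,w_H\big(\beta/\sqrt{\det\beta}\big).
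\]
These functions are smooth with compact support, and only finitely many $g_\tau$ are non-zero. Let $\Lambda\in\mathcal K$. Write $\beta=\beta_0\gamma$, where $\gamma\in M_2(\Z)$ and $\beta_0$ is a basis of $\Lambda$ in a fixed compact subset of $G$.

Call $\tau$ \emph{degenerate} if $\tau v_l=\pm v_i$ for some $i,l$. For given $i$, $l$ and sign, these $\tau$ form a coset of the cyclic stabilizer of $v_l$. Along this coset, the first row of $\beta\tau$ moves by integer multiples of $x(\beta v_i)v_l^\perp$. By \eqref{eq:supp}, for each $\beta\in\operatorname{supp}w_H$ only $O(1)$ degenerate $\tau$ satisfy $w_H(\beta\tau)\ne0$, uniformly in $H$. So the degenerate terms of \eqref{eq:expand} total
\[
\ll\frac1{HN^4}\sum_{\beta\in\Lambda^2}\varpi(\det\beta)g(\beta/N)\le\frac1H\int_{M_2(\R)}g+O_{H,\mathcal K}(\ell^{-2^{-K}})+o(1),
\]
by Lemma~\ref{le:sieve} with $f_i=1$ and $\varrho=1$. Moreover, $\int g$ is a constant multiple of $\int_Gw_H=\int_Gw$.

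If $\tau$ is not degenerate, the $2k$ vectors $v_i,\tau v_l$ are pairwise non-collinear. The factors $\rho$ depend only on $\gamma\bmod q$. So Lemma~\ref{le:sieve} lets us replace $\varpi$ by $\varpi_0$. What remains is an average of $\prod_i\xi(\beta_0\gamma v_i)\,\xi(\beta_0\gamma\tau v_i)$ against a smooth weight and a $W$-periodic weight. All the arguments of $\xi$ lie in $\mathbb D_{AN}$, for some $A$ depending on $H$. Let $R\in[AN,2AN]$. By the generalized von Neumann inequality for bounded functions \cite[Appendix~C]{GT1}, this average is $O_{H,\mathcal K,\ell}(\mathcal U_K(\omega,R))+o(1)$. (After Fourier expansion, both weights are absorbed into the functions of $\gamma v_1$ and $\gamma\tau v_1$. One then applies the Cauchy--Schwarz inequality along the rank-one matrices which kill one of the $2k$ vectors.)

Since $\Theta_j$ is bounded independently of $H$, we obtain
\begin{multline*}
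\int\Theta_j\,d\nu\le O\Big(\frac1H+\nu(\Lambda\notin\mathcal K)\Big)+O_{H,\mathcal K}(\ell^{-2^{-K}})\\
+O_{H,\mathcal K,\ell}\Big(\inf_{AN\le R\le2AN}\int\mathcal U_K(\omega,R)\,d\nu\Big)+o(1)
\end{multline*}
as $j\to\infty$. Let $\vep>0$. By \eqref{eq:gowers}, the infimum is less than $\vep$ for a proportion $1-o(1)$ of the $j\in[J,2J]$, as $J\to\infty$. So the sum of $1/j$ over these $j$ diverges. On the other hand, in Proposition~\ref{pr:entropy} applied to $w_H$, the sum of $1/j$ over the $j$ with $\vep_j>\vep$ converges. Hence there are arbitrarily large $j$ for which both quantities are at most $\vep$. We let $j\to\infty$ along them, then $\vep\to0$, then $\ell\to\infty$, and finally let $\mathcal K$ exhaust the space of lattices. This proves \eqref{eq:final}, and so \eqref{eq:main}.

The last assertion follows by cutting $[1,\infty)$ into the intervals $[T^i,T^{i+1})$.
\end{proof}

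\subsection{Quadratic polynomials along short progressions}

\begin{proof}[Proof of Theorem~\ref{th:poly}]
We may assume that $P(t)=At^2+Bt+C$ with $A>0$. Its discriminant $D$ is not a square. To integers $d\ge1$ and $r$ with $d\mid P(r)$, associate the form
\[
Q=[Ad,\ 2Ar+B,\ P(r)/d]\in\cQ_D .
\]
This is a bijection onto the forms with $a>0$, $A\mid a$ and $b\equiv B\pmod{2A}$. We have $P(r+dh)=d\,Q(h,1)$ and $Ad=Q(1,0)$. Therefore
\[
\prod_{i\le k}\lio(P(r+dh_i))=\lio(A)^k\,\lio(Q(1,0))^k\prod_{i\le k}\lio(Q(h_i,1)).
\]
The vectors $(1,0),(h_1,1),\dots,(h_k,1)$ are pairwise non-collinear. Up to $O(1)$ exceptions, the condition $(d,r)\in\mathcal R(M)$ means that $(a/M,b/a)\in(0,A]\times[0,2)$. The pairs with $d\le\vep M$ number $O(\vep M)$. So Theorem~\ref{th:main} shows that each correlation tends to $0$ along a set of logarithmic density one. There are countably many correlations, and a diagonal argument gives a single set $\mathcal M$.
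\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sarnak}]
By Theorem~\ref{th:poly}, for fixed $H$ the limit in $M$ is the expectation of
\[
\sup_{y\in Y}\Big|\frac1H\sum_{0\le h<H}f(S^hy)\,s_h\Big|,
\]
where the $s_h$ are independent fair signs. Fix $\vep>0$. Since the entropy is zero, the vectors $(f(S^hy))_{h<H}$, $y\in Y$, are covered by $e^{o(H)}$ balls of radius $\vep$ for the supremum norm. For the centre of each ball, Hoeffding's inequality shows that the average exceeds $\vep$ with probability $O(e^{-cH})$, where $c=c(\vep,f)>0$. So the expectation is at most $2\vep+o(1)$.

For the last assertion, take $S(x_0,\dots,x_n)=(x_0,x_1+x_0,\dots,x_n+x_{n-1})$ on the torus, and $f=e(x_n)$. This system has zero entropy, and its orbits produce all polynomial phases of degree at most $n$.
\end{proof}

\section{Remarks on the method}

\begin{Remark}
Theorem~\ref{th:main} also holds with $\mob(|Q(v_i)|)$ in place of $\lio(Q(v_i))$. Indeed, the condition that $Q(v_i)$ be free of squares of primes $p\le z$ can be included in $\rho$. Under \eqref{eq:supp}, a change of basis turns $Q(v_i)$ into the first coefficient $a'\asymp M$ of a form whose second coefficient is $O(M)$. For $p\nmid2D$, counting the square roots of $D$ modulo $4a'$ shows that $O(M/p^2)$ such forms have $p^2\mid a'$. So the primes $p>z$ contribute $O(1/z)$ to $C(M)$.
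\end{Remark}

\begin{Remark}
In \cite[Section~5]{ALR}, the relation between the geodesic and horocycle flows is what prevents the powers of a horocycle map from being asymptotically orthogonal. Here the same relation gives the subadditivity in Proposition~\ref{pr:entropy}. It requires invariance under $a_M$, and this is why our results hold at almost all scales. We do not prove them at every scale.
\end{Remark}

\begin{Remark}
Our results do not give Chowla's conjecture for $\lio(n+h_1)\cdots\lio(n+h_k)$. The proof of Theorem~\ref{th:nil} rests on \eqref{eq:loop}, whereas over $\Z$ multiplication by $p$ sends a short interval far away from itself. Nor do they give $\sum_{n\le M}\lio(P(n))=o(M)$. In Theorem~\ref{th:poly}, an integer $n$ is counted once for each divisor of $P(n)$ in a range comparable to $n$, and we do not know how to remove this weight.
\end{Remark}

\end{document}
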